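\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ov}{\mathrm{Ov}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\so}{\mathsf{o}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\norm}[1]{\Vert#1\Vert}

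\title[Fractional moments and the exponent $1/3$]{Fractional Moments and the Exponent $1/3$ for Polymers and First-Passage Percolation in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider the discrete stochastic heat equation on $\Z^d$, in any dimension, with a solid-on-solid kernel and a general i.i.d.\ multiplicative noise of any strength. For almost every tilt, we prove that the centered $p$-th moment Lyapunov exponent is $O(|p|^3)$, that the tails obey a $\frac32$-power bound, and that the free energy fluctuates by at most $n^{1/3}$, up to a logarithm. The method also applies to undirected first-passage percolation with bounded continuous weights. There we prove, in every dimension and for almost every normal direction, that the passage time to a half-space at distance $n$ has variance at most $n^{2/3+o(1)}$. No exact formula, explicit invariant measure, or unproven curvature hypothesis is used.
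\end{abstract}
\maketitle

\section{Introduction}
This article concerns the discrete Stochastic Heat Equation (SHE) in $d\ge1$ spatial dimensions,
\begin{align}\label{e.she}
\calZ(n+1,z)=w(n+1,z)\sum_{y\in\Z^d}\calZ(n,y)J(z-y),\qquad (n,z)\in\Z_{\ge0}\times\Z^d,
\end{align}
where the $w(n,z)$ are positive i.i.d.\ random variables. The solution $\calZ_x$ started from $\ind_{\{x\}}$ is the partition function of a directed polymer in a random environment, and its logarithm solves a lattice version of the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ}. Write $|\cdot|$ for the $\ell^1$ norm. We assume that $J>0$ and that, for some nonempty open convex $\Theta\subset\R^d$,
\begin{align}\label{e.ass}
\Ex[w^2+w^{-2}]<\infty,\qquad \sup_{|z-z'|=1}\frac{J(z')}{J(z)}<\infty,\qquad \sum_zJ(z)e^{\theta\cdot z}<\infty\ \text{ for }\theta\in\Theta .
\end{align}
A basic example is $J(z)=e^{-|z|}$ and $w=e^{\beta\omega}$, with $\omega$ Gaussian and $\beta$ arbitrary. This is a solid-on-solid polymer of the kind introduced in \cite{HH}. The free energy with tilt $\theta\in\Theta$ and its limit are
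\begin{align}\label{e.H}
\calH_\theta(n,x):=\log\sum_z\calZ_x(n,z)e^{\theta\cdot(z-x)},\qquad \lambda(\theta):=\lim_{n\to\infty}\tfrac1n\Ex\calH_\theta(n,0).
\end{align}

For the continuum SHE with $d=1$, the large time behavior is known exactly. The free energy fluctuates on the scale $t^{1/3}$ \cite{ACQ}. Das and Tsai \cite{DT} proved that its centered Lyapunov exponent is $p^3/12$ for every real $p>0$, extending Kardar's formula \cite{Kar} for integer $p$, and deduced the upper-tail rate function $\frac43y^{3/2}$. The powers $\frac13$, $3$, and $\frac32$ express a single scaling law. They are expected to be universal in $d=1$, and the fluctuations are expected to be smaller in higher dimensions.

Proofs of these powers have relied on exact formulas, as in \cite{Joh,ACQ,DT}, or on an explicit invariant measure, as in \cite{BCS,Sep,EJS} and the non-integrable work \cite{LNS}. Without such structure, the available bounds are close to the Gaussian ones. In First-Passage Percolation (FPP), Kesten \cite{Kes} bounded the variance of the passage time over distance $n$ by $Cn$. Benjamini, Kalai, and Schramm \cite{BKS} obtained $Cn/\log n$. Their bound was extended to general weights in \cite{BR,DHS} and to polymers in \cite{AZ}. Accordingly, the mean is known to converge with an error $n^{1/2+o(1)}$ \cite{Ale}, and geodesics in a direction of curvature are known to wander at most $n^{3/4+o(1)}$ \cite{NP}. Improving the variance bound by a power of $n$ is a long-standing problem; see \cite[Chapter 3]{ADH}.

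In this paper we prove that the one-dimensional KPZ exponents are upper bounds in \emph{every} dimension. Call a convex function $g$ \textbf{regular} at $\theta_0$ if, for some vector $\bv$ and some $K<\infty$,
\begin{align}\label{e.reg}
g(\theta_0+u)\le g(\theta_0)+\bv\cdot u+K|u|^2\qquad\text{for all small }u.
\end{align}
In this case $\bv=\nabla g(\theta_0)$. By Alexandrov's theorem, a convex function has a second-order expansion almost everywhere, so it is regular \emph{almost everywhere}. This applies to the convex function $\lambda$.

\begin{theorem}\label{t.she}
Consider \eqref{e.she} in any dimension, under the assumption \eqref{e.ass}.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item For every $\theta\in\Theta$, we have $\Var(\calH_\theta(n,x)-\calH_\theta(n,0))\le C|x|$ for all $n$ and $x$.
\item If $\lambda$ is regular at $\theta$, in particular for almost every $\theta\in\Theta$, then for all $n\ge2$,
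\begin{align*}
\Ex\big[(\calH_\theta(n,0)-n\lambda(\theta))^2\big]\le Cn^{2/3}(\log n)^{4/3}.
\end{align*}
With probability tending to one, the polymer ends within $Cn^{2/3}(\log n)^{1/3}$ of $n\nabla\lambda(\theta)$.
\item For the same $\theta$, all real $|p|\le c$, and all $y\in(0,1]$,
\begin{align*}
\limsup_{n\to\infty}\tfrac1n\log\Ex\big[e^{p(\calH_\theta(n,0)-n\lambda(\theta))}\big]&\le C|p|^3,\\
\limsup_{n\to\infty}\tfrac1n\log\Pr\big[|\calH_\theta(n,0)-n\lambda(\theta)|\ge ny\big]&\le-cy^{3/2}.
\end{align*}
\end{enumerate}
The constants $c,C\in(0,\infty)$ depend only on the model and on $\theta$.
\end{theorem}

The method needs neither a positive temperature nor directed paths. Give the undirected edges of $\Z^{d+1}$ i.i.d.\ weights $\tau$, and assume that
\begin{align}\label{e.assfpp}
\tau\text{ takes values in }[a,b]\subset(0,\infty)\text{ and has a positive Lipschitz density on }[a,b].
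\end{align}
The uniform law is an example. Let $T(y,z)$ be the least weight of a path from $y$ to $z$. Let $\mu(z):=\lim\frac1nT(0,nz)$ be the limiting norm, and let $\mu^*(\phi):=\sup\{\phi\cdot z:\mu(z)\le1\}$ be its dual. Regularity of $\mu^*$ at $\phi$ means that the limit shape lies in a Euclidean ball that touches it with normal $\phi$, which is the curvature condition of \cite{NP}. Set $T_\phi(r):=\min\{T(0,z):\phi\cdot z\ge r\}$ and $\Pi_n:=\{n\}\times\Z^d$.

\begin{theorem}\label{t.fpp}
Consider FPP on $\Z^{d+1}$, for any $d\ge1$, under the assumption \eqref{e.assfpp}.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item For $x\in\Pi_0$ and $n\ge2$, we have $\Var(T(x,\Pi_n)-T(0,\Pi_n))\le C|x|(\log n)^{2d+3}$.
\item Let $\mu^*(\phi)=1$, and let $\mu^*$ be regular at $\phi$, as it is in almost every direction. For $r\ge2$, with probability at least $1-Cr^{-10}$,
\begin{align*}
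|T_\phi(r)-r|\le Cr^{1/3}(\log r)^{2d+2},
\end{align*}
and the optimal path stays within $Cr^{2/3}(\log r)^{2d+2}$ of the line spanned by $\nabla\mu^*(\phi)$. In particular, $\Var T_\phi(r)\le r^{2/3+o(1)}$.
\end{enumerate}
\end{theorem}

\begin{remark}
To our knowledge, these are the first power improvements of the linear variance bound for such models, even in the plane. They are upper bounds only, and we do not expect them to be sharp when $d\ge2$. We do not know how to verify regularity at a prescribed point, such as $\theta=0$. The second condition in \eqref{e.ass} excludes the nearest-neighbor kernel. Finally, for \emph{point-to-point} passage times and partition functions, we obtain the exponent $\frac13$ only under the additional hypothesis of nondegenerate curvature; see Proposition~\ref{p.p2p}.
\end{remark}

Both theorems follow from a refined estimate that has the same form in the two models. For FPP, set $\Theta:=\{\theta\in\R^d:\theta\cdot z<\mu(0,z)\text{ for all }z\in\R^d\setminus\{0\}\}$ and
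\begin{align}\label{e.Hfpp}
\calH_\theta(n,x):=\max_{z\in\Z^d}\big\{\theta\cdot(z-x)-T((0,x),(n,z))\big\},
\end{align}
and define $\lambda$ as in \eqref{e.H}. Write $\norm{\cdot}_q$ for the $L^q(\Pr)$ norm, and set
\begin{align*}
Q:=q\ \text{ for the SHE},\qquad Q:=q^{2d+3}\ \text{ for FPP}.
\end{align*}

\begin{theorem}\label{t.refined}
In either model, let $\lambda$ be regular at $\theta_0\in\Theta$. There exist $C,\eta_0>0$ such that, for all $n\ge1$, $q\ge2+\log n$, $\eta\in(0,\eta_0]$, and $|\theta-\theta_0|\le\eta$,
\begin{align*}
\norm{\calH_\theta(n,0)-n\lambda(\theta)}_q\le C\big(\sqrt{Qn\eta}+Q/\eta\big).
\end{align*}
Optimizing over $\eta$ gives $\norm{\calH_{\theta_0}(n,0)-n\lambda(\theta_0)}_q\le C(n^{1/3}Q^{2/3}+Q)$.
\end{theorem}

\subsection{An issue of overcounting}
The heart of the matter is the diffusive bound on spatial increments in Theorems~\ref{t.she}(a) and \ref{t.fpp}(a). Suppose that the free energy fluctuates by $\sigma$ and that the path wanders by $\ell$. Curvature suggests $\ell^2/n\lesssim\sigma$; see \cite{NP,Cha} for rigorous forms of this relation. Free energies at distance $\ell$ are nearly independent, so diffusive increments give $\sigma^2\lesssim\ell$. Together these yield $\sigma\lesssim n^{1/3}$.

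In solvable models, diffusive increments come from a random-walk invariant measure. Concentration inequalities do not supply a substitute. They charge $\calH_\theta(n,x)-\calH_\theta(n,0)$ one unit of variance for every step taken before the two paths merge, whereas the weights on these portions of the paths nearly cancel.

\subsection{Moving one source}
We run the equation from two sources at once: a red one at $x$, and a blue one at $0$ with weight $e^k$. We compare the expected free energy with the one obtained when $x$ is replaced by a neighbor $x+\be$. To interpolate between the two, we run the system up to time $s$, translate its \emph{entire red part} by $\be$, and let it continue. At $s=0$ this moves the source. At $s=n$ it has no effect.

Since the future noise is i.i.d., postponing the translation from time $s$ to time $s+1$ costs nothing, except where the two colors touch. We bound the cost there by the probability that the paths from the two sources meet for the \emph{first} time at that place. These probabilities sum to at most one. Integrating over $k$, we find that each unit of separation adds a bounded amount to the variance of the increment.

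The search for such a cancellation was prompted by Gu and Quastel \cite{GQ}, who derived the Brownian invariance of the KPZ equation from an exact cancellation for a pair of polymers. Two-colored growth is the competition model of \cite{HP}, and at positive temperature we color along a random tree of polymer paths, as in \cite{GRSY}. For FPP we also use a modification argument, in the tradition of \cite{BK,DEP}.

\subsection*{Outline}
Section~\ref{s.frame} puts the two models in a common framework and states the increment inequality. We prove this inequality for the SHE in Section~\ref{s.she} and for FPP in Section~\ref{s.fpp}. Section~\ref{s.proof} derives the theorems from it.

\section{Basic framework}\label{s.frame}
We write $c,c',C$ for positive finite constants whose values may vary. They depend on the model, and they are uniform for $\theta$ in compact subsets of $\Theta$.

For the SHE, let $\calL(s,x;t,z)$ be the logarithm of the solution at $(t,z)$ started from $\ind_{\{x\}}$ at time $s$, and let $\bigoplus_za_z:=\log\sum_ze^{a_z}$. For FPP, let $\calL(s,x;t,z):=-T((s,x),(t,z))$ and $\bigoplus_za_z:=\sup_za_z$. In both cases $\calL$ is stationary under translations, and
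\begin{align}\label{e.comp}
\calL(r,x;t,z)=\bigoplus\nolimits_y\big(\calL(r,x;s,y)+\calL(s,y;t,z)\big),\qquad r<s<t.
\end{align}
Given $n$ and $\theta$, define the endpoint weights and their overlap by
\begin{align*}
\rho_x(z):=e^{\calL(0,x;n,z)+\theta\cdot(z-x)-\calH_\theta(n,x)},\qquad
\log\Ov_x:=\bigoplus\nolimits_z\tfrac12\log\big(\rho_0(z)\rho_x(z)\big).
\end{align*}
By the definitions,
\begin{align}\label{e.tilt}
\bigoplus\nolimits_z\big(\log\rho_x(z)+u\cdot(z-x)\big)=\calH_{\theta+u}(n,x)-\calH_\theta(n,x).
\end{align}
The Cauchy--Schwarz inequality then gives $\Ov_x\le1$ and, whenever $\theta\pm u\in\Theta$,
\begin{align}\label{e.ov}
\Ov_x\le e^{(W-u\cdot x)/2},\qquad W:=\calH_{\theta+u}(n,0)-\calH_\theta(n,0)+\calH_{\theta-u}(n,x)-\calH_\theta(n,x).
\end{align}

For FPP we use two standard facts:
\begin{align}\label{e.tal}
\mu(z)\le\Ex T(0,z)\le\mu(z)+o(|z|),\qquad \Pr\big[|T(0,z)-\Ex T(0,z)|\ge y\big]\le Ce^{-cy^2/|z|}.
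\end{align}
The first comes from subadditivity \cite[Chapter 2]{ADH}. The second is Talagrand's inequality \cite{Tal}, since $T(0,z)$ is a concave function of bounded independent weights with Euclidean Lipschitz constant $(b|z|/a)^{1/2}$. For $v\in\Z^{d+1}$, the product $\theta\cdot v$ refers to the last $d$ coordinates of $v$. Fix $\e>0$ with $\theta\cdot z\le(1-3\e)\mu(0,z)$ on $\R^d$, and set
\begin{align*}
G(v):=\inf_{w\in\Pi_n}\{T(v,w)-\theta\cdot w\},\qquad
\Xi(w):=\sup_{w'\in\Pi_n}\big\{\e a|w'-w|-T(w,w')+\theta\cdot(w'-w)\big\},
\end{align*}
the latter for $w\in\Pi_n$. A union bound with \eqref{e.tal} gives
\begin{align}\label{e.Xi}
\Pr[\Xi(w)\ge y]\le Ce^{-cy}.
\end{align}
Let $w_0:=(n,0)$. If $T(0,v)+T(v,w)-\theta\cdot w\le bn+K$ for some $w\in\Pi_n$, then $\e a|w-w_0|\le2bn+K+\Xi(w_0)$ and $a|v|\le bn+K+\theta\cdot w$. Hence the infimum defining $G$ is attained, $|G(0)|\le bn+\Xi(w_0)$, and
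\begin{align}\label{e.confine}
T(0,v)+G(v)\le G(0)+K\quad\Longrightarrow\quad|v|\le C(n+K+\Xi(w_0)).
\end{align}
Combining this with \eqref{e.tal} shows that $\lambda$ exists and that
\begin{align}\label{e.lambda}
\lambda(\theta)=\sup_{y\in\R^d}\{\theta\cdot y-\mu(1,y)\}.
\end{align}
For the SHE, $\lambda$ exists because $\Ex\calH_\theta(n,0)$ is superadditive, by \eqref{e.comp} and Jensen's inequality.

In both models,
\begin{align}\label{e.apriori}
\Ex e^{c|\calH_\theta(n,0)|}\le e^{Cn},\qquad \Ex[\rho_0(z)^{c}]\le e^{Cn-c'|z|}.
\end{align}
For FPP, the first bound follows from \eqref{e.Xi}. For the SHE, compute $\Ex e^{\calH_\theta}$, and bound $\Ex e^{-\calH_\theta}$ by keeping a single path. The second bound follows from the first, H\"older's inequality, and \eqref{e.tilt} with $u$ a small multiple of the vector of signs of $z$.

Write $X_\theta(n):=\calH_\theta(n,0)-\Ex\calH_\theta(n,0)$. These random fluctuations control the nonrandom ones.

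\begin{lemma}\label{l.double}
For $q\ge2+\log n$, we have $|\Ex\calH_\theta(2n,0)-2\Ex\calH_\theta(n,0)|\le C(1+\norm{X_\theta(n)}_q)$.
\end{lemma}
\begin{proof}
By \eqref{e.comp},
\begin{align*}
I:=\calH_\theta(2n,0)-\calH_\theta(n,0)-\Ex\calH_\theta(n,0)=\bigoplus\nolimits_z(\log\rho_0(z)+X_z),
\end{align*}
where each $X_z$ has the law of $X_\theta(n)$. Let $X^*:=\max_{|z|\le n^2}|X_z|$, so that $\Ex X^*\le(3n^2)^{d/q}\norm{X_\theta(n)}_q\le C\norm{X_\theta(n)}_q$. Let $I':=\bigoplus_{|z|>n^2}(\log\rho_0(z)+|X_z|)$. By \eqref{e.apriori}, for a small $c$,
\begin{align}\label{e.far}
\Ex e^{cI'}\le\sum_{|z|>n^2}e^{Cn-c'|z|}\le Ce^{-n}.
\end{align}
On the event $\{I'<-\log2\}$ we have $|I|\le X^*+\log2$. The complement has probability at most $Ce^{-n}$, and $\norm{I}_2\le Cn$. Hence $\Ex|I|\le\Ex X^*+C$.
\end{proof}

We now state the increment inequality. Fix $n\geq1$, $\theta\in\Theta$, and a coordinate vector $\be\in\Z^d$, and set
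\begin{align*}
F_m:=\calH_\theta(n,m\be)-\calH_\theta(n,0).
\end{align*}
Then $\Ex F_m=0$. Also $|F_{m+1}-F_m|\le C$, by \eqref{e.ass} for the SHE and by the triangle inequality for FPP. Let $\zeta$ be an independent logistic variable, with density $e^y/(1+e^y)^2$. It satisfies $\Ex(y+\zeta)_+=\log(1+e^y)$ and $\norm{\zeta}_q\le Cq$.

\begin{proposition}\label{p.key}
Let $q\ge2$ for the SHE, and $q\ge2+\log n$ for FPP. Let $f(y):=|y|^q$. For each $m\ge1$ there is a random variable $\Lambda\ge0$, independent of $\zeta$, such that $q\norm{\Lambda}_{2q}\le CQ$ and
\begin{align}\label{e.key}
\Ex f(F_{m+1}+\zeta)-\Ex f(F_m+\zeta)\le\Ex\big[f''(F_m+\zeta)\,\Lambda\,\Ov_{m\be}\big].
\end{align}
\end{proposition}

Both proofs use the following elementary identity. It holds for convex $g\in C^2$ of polynomial growth, and for variables $Y,Y'$ with all moments and equal means:
\begin{align}\label{e.hinge}
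\Ex g(Y')-\Ex g(Y)=\int_\R g''(k)\big(\Ex(Y'-k)_+-\Ex(Y-k)_+\big)\,\d k.
\end{align}

\section{Increments of the stochastic heat equation}\label{s.she}
The goal of this section is to prove Proposition~\ref{p.key} for the SHE, with $\Lambda$ a constant.

Fix $x=m\be$ and $k\in\R$. Write $J_\theta(z):=J(z)e^{\theta\cdot z}$ and $w_s:=w(s,\cdot)$. Define forward and backward partition functions by
\begin{align*}
Z_0&:=\ind_{\{x\}}+e^k\ind_{\{0\}},&U_s(z)&:=\sum\nolimits_yZ_{s-1}(y)J_\theta(z-y),\qquad Z_s:=w_sU_s,\\
B_n&:=1,&B_{s-1}(y)&:=\sum\nolimits_zJ_\theta(z-y)w_s(z)B_s(z).
\end{align*}
Then $B_0=e^{\calH_\theta(n,\cdot)}$, and \eqref{e.ass} gives
\begin{align}\label{e.harnack}
C^{-1}B_s(z)\le B_s(z+\be)\le CB_s(z).
\end{align}

We color the sites as follows. Set $\chi_0(x):=1$ (red) and $\chi_0(0):=0$ (blue). Given the environment, each site $(s,z)$ with $s\ge1$ independently chooses a parent $(s-1,y)$ with probability $Z_{s-1}(y)J_\theta(z-y)/U_s(z)$, and takes its color. Given the environment and the earlier colors, the $\chi_s(z)$ are therefore independent Bernoulli variables with means
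\begin{align*}
r_s(z):=U_s(z)^{-1}\sum\nolimits_yZ_{s-1}(y)J_\theta(z-y)\chi_{s-1}(y).
\end{align*}
The interpolation is
\begin{align*}
V_s:=\Ex\log\sum\nolimits_zZ_s(z)B_s(z+\chi_s(z)\be),\qquad 0\le s\le n.
\end{align*}
These numbers are finite by \eqref{e.harnack} and \eqref{e.apriori}, and
\begin{align}\label{e.ends}
V_0-V_n=\Ex\log(1+e^{F_{m+1}-k})-\Ex\log(1+e^{F_m-k}).
\end{align}
Let $\pi_s(z):=Z_s(z)B_s(z)/\sum_yZ_s(y)B_s(y)$. This is the law at time $s$ of the polymer with two sources.

\begin{lemma}\label{l.step}
For $1\le s\le n$, we have $V_{s-1}-V_s\le C\,\Ex\sum_z\pi_s(z)^2r_s(z)(1-r_s(z))$.
\end{lemma}
\begin{proof}
We drop the subscript $s$. Note that $w$ is independent of $(U,B,r,\chi)$. For $t\in[0,1]^{\Z^d}$, set
\begin{align*}
\Phi(t):=\log\sum\nolimits_zU(z)\big(t_z(wB)(z+\be)+(1-t_z)(wB)(z)\big).
\end{align*}
Expanding $B_{s-1}$ by one step gives $V_{s-1}=\Ex\Phi(r)$.

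We first compare $\Phi(r)$ with $\Phi(\chi)$. Let $\nu$ be the probability vector proportional to $UB$, and let $\underline w(y):=\min\{w(y),w(y+\be)\}$. By \eqref{e.harnack} and Jensen's inequality, uniformly in $t$,
\begin{align*}
|\partial_{t_z}^2\Phi|\le C\nu(z)^2\frac{(w(z)+w(z+\be))^2}{(\sum_y\nu(y)\underline w(y))^2}
\le C\nu(z)^2\sum_y\nu(y)\frac{(w(z)+w(z+\be))^2}{\underline w(y)^2}.
\end{align*}
By \eqref{e.ass}, the mean of the last expression over $w$ is at most $C\nu(z)^2$. Replace $r(z)$ by $\chi(z)$ one site at a time, and use Taylor's formula. The first-order terms have mean zero. Given the environment, $\Phi$ is bounded and continuous in the product topology, so we may pass to the limit and obtain
\begin{align}\label{e.color}
\Ex\Phi(r)-\Ex\Phi(\chi)\le C\,\Ex\sum\nolimits_z\nu(z)^2r(z)(1-r(z)).
\end{align}
We have $\pi(z)=\nu(z)w(z)/\sum_y\nu(y)w(y)$. Averaging over $w$ gives $\Ex_w[\pi(z)^2]\ge1/\Ex_w[\pi(z)^{-2}]\ge c\nu(z)^2$. Hence $\nu$ may be replaced by $\pi$ in \eqref{e.color}.

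It remains to show that $\Ex\Phi(\chi)\le V_s$. Condition on $(U,B,\chi)$, and put $\psi(z):=z+\chi(z)\be$ and $A(z):=U(z)B(\psi(z))$. The claim becomes
\begin{align*}
\Ex_w\log\sum\nolimits_zA(z)w(\psi(z))\le\Ex_w\log\sum\nolimits_zA(z)w(z).
\end{align*}
In each nonempty fiber $\psi^{-1}(y)$, choose a point $z_y$ at random with probability proportional to $A$. These points are distinct, so $\sum_zA(z)w(z_{\psi(z)})$ has the same law as the sum on the left. Its mean over the choices is the sum on the right. Jensen's inequality proves the claim.
\end{proof}

\begin{lemma}\label{l.sum}
Let $\alpha:=e^{F_m-k}/(1+e^{F_m-k})$, and let $\Ex_\chi$ denote the mean over the colors. Then
\begin{align*}
\sum_{s=1}^n\sum_z\pi_s(z)^2\,\Ex_\chi[r_s(z)(1-r_s(z))]\le\alpha(1-\alpha)\Ov_x.
\end{align*}
\end{lemma}
\begin{proof}
Fix the environment, and take two independent samples of the polymer with two sources. Read backward in time, each is a Markov chain whose transitions are the parent probabilities. Now start two lines at $(s,z)$ with independent first steps, and let them follow the parents afterward. The probability that the first ends at $x$ and the second at $0$ is $\Ex_\chi[r_s(z)(1-r_s(z))]$. On this event the lines do not meet at any time before $s$, and as long as they have not met they move independently.

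The $(s,z)$ term is therefore the probability that the first sample starts at $x$, the second starts at $0$, and they meet for the first time at $(s,z)$. The sum equals $\alpha(1-\alpha)$ times the probability that independent polymers from $x$ and from $0$ meet. Read forward in time, these two polymers have the same Markov transitions, so they can be joined once they meet. The meeting probability is thus at most $\sum_z\min\{\rho_x(z),\rho_0(z)\}\le\Ov_x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key} for the SHE]
By \eqref{e.ends} and the two lemmas,
\begin{align*}
\Ex(F_{m+1}+\zeta-k)_+-\Ex(F_m+\zeta-k)_+\le C\,\Ex[\alpha(1-\alpha)\Ov_x].
\end{align*}
Given the environment, $\alpha(1-\alpha)$ is the density of $F_m+\zeta$ at $k$. Multiply by $f''(k)$, integrate over $k$, and use \eqref{e.hinge}.
\end{proof}

\section{Increments in first-passage percolation}\label{s.fpp}
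Fix $x=m\be$. Call $\sx:=(0,x)$ and $\so:=(0,0)$ the \textbf{sources}, and identify $\be$ with $(0,\be)$. The \textbf{value} of a path that ends at $w\in\Pi_n$ is its weight minus $\theta\cdot w$. Let $\gamma_v$ be the path from $v$ of least value $G(v)$. Almost surely, these paths and all point-to-point geodesics are unique. Set
\begin{gather*}
\Delta(v):=T(\sx,v)-T(\so,v),\qquad \Delta_\infty:=G(\sx)-G(\so)=-F_m-\theta\cdot x,\\
\delta(v):=\max_{s\in\{\sx,\so\}}\{T(s,v)+G(v)-G(s)\}.
\end{gather*}
A small $\delta(v)$ means that $v$ is nearly optimal for both sources. For every $v$,
\begin{align}\label{e.defect}
|\Delta(v)-\Delta_\infty|\le\delta(v),\qquad \Ov_x\ge e^{-\delta(v)}.
\end{align}
For the second bound, consider the endpoint of $\gamma_v$. We write $B(v,R)$ for the $\ell^1$ ball.

\subsection{The interpolation}
\begin{proposition}\label{p.interp}
There exist constants $K,R,C$ with the following property. Let $\calN:=\{v:\delta(v)\le K\}$. For $k\in\R$, let $\calN_k$ consist of those $v\in\calN$ with $|\Delta(v)-k|\le K$ that either are sources or satisfy $\min_{B(v,R)}\Delta\le k\le\max_{B(v,R)}\Delta$. Then
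\begin{align*}
\Ex\min\{G(\sx+\be),G(\so)+k\}\ge\Ex\min\{G(\sx)-\theta\cdot\be,G(\so)+k\}-C\,\Ex[\#\calN_k].
\end{align*}
\end{proposition}
\begin{proof}
\textbf{Step 1: the shifted problems.}
Let $A(v):=\min\{T(\sx,v),T(\so,v)+k\}$ be the arrival time at $v$. Give $v$ the color $\chi(v)=1$ if the first term is the smaller one, and $\chi(v)=0$ otherwise. Ties have probability zero. Put $\psi(v):=v+\chi(v)\be$ and $M:=\min\{G(\sx),G(\so)+k\}$. Note that $A(v)+G(v)\ge M$ for every $v$.

For $t\in a\Z$, let $D_t:=\{v:A(v)<t\}$. Let $\mathcal F_t$ be generated by $D_t$ and the weights of the edges that touch it. For each finite set $D$, the event $\{D_t=D\}$ depends only on the edges that touch $D$. Hence, given $\mathcal F_t$, the other weights are i.i.d.\ with their original law. Since all weights are at least $a$, the set $D_{t+a}$, with its arrival times and colors, is $\mathcal F_t$-measurable.

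An \textbf{entry} at time $t$ is a triple $(v,\alpha,j)$ with $v\notin D_t$, of one of the forms
\begin{align*}
(v,A(u)+\tau_{uv},\chi(u))\ \text{ for a neighbor }u\in D_t,\qquad(\sx,0,1),\qquad(\so,k,0).
\end{align*}
Every entry has $\alpha\ge A(v)\ge t$. Given an environment $\tau^*$, reset to $b$ the weights of all edges that touch $\psi(D_t)$, and let $U_t(\tau^*)$ be the least of the following numbers:
\begin{enumerate}[label=(\roman*)]
\item $A(u)-\theta\cdot\psi(u)$, for $u\in D_t\cap\Pi_n$;
\item $\alpha$ plus the value of a path from $v+j\be$ to $\Pi_n$, for an entry $(v,\alpha,j)$ at time $t$.
\end{enumerate}
Let $V_t:=\Ex U_t(\tau^*)$, where $\tau^*$ is an i.i.d.\ environment independent of $\mathcal F_t$. For $t\le\min\{0,k\}$ we have $V_t=\Ex\min\{G(\sx+\be),G(\so)+k\}$.

\smallskip\textbf{Step 2: a coupling.}
Fix $t$, and write $D:=D_{t+a}$ and $D^+:=D\cup(D+\be)$. Obtain $\tau''$ from $\tau$ by resampling the edges that touch $D$. Then $\tau''$ is i.i.d.\ and independent of $\mathcal F_{t+a}$.

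Call $u\in D\setminus D_t$ \emph{clean} if $D\cap B(u,3)$ has a single color. For each clean $u$ and each neighbor $u'\notin D$, give the edge $\{u,u'\}+\chi(u)\be$ the weight $\tau_{uu'}$. By cleanliness, no edge is assigned twice. Let $\tau'$ agree with $\tau''$ on the remaining edges. The edges $\{u,u'\}$ are selected by $\mathcal F_t$ and do not touch $D_t$, so $\tau'$ is i.i.d.\ and independent of $\mathcal F_t$.

Thus $U':=U_t(\tau')$ and $U'':=U_{t+a}(\tau'')$ have means $V_t$ and $V_{t+a}$. Both are computed with weights in $[a,b]$, and these weights agree with $\tau$ on the edges that do not touch $D^+$.

\smallskip\textbf{Step 3: rough bounds.}
We first claim that $U',U''\le M+C$. Let $t'\in\{t,t+a\}$, and consider the path that attains $M$. If it ends in $D_{t'}$, use (i). Otherwise its first vertex $v\notin D_{t'}$ carries an entry $(v,A(v),j)$. Go from $v+j\be$ to $v$, and then follow the path. Along it, $A$ starts from at least $t$ and grows by at least $a$ per step, whereas $A<t+a+b$ on $D^+$. So at most $C$ of its edges touch $D^+$, which proves the claim.

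If $U'$ is attained in (i), then $U'\ge M-C$ and $U''\le U'$. Suppose instead that $U'$ is attained by an entry $(v,\alpha,j)$ and a path $\pi=(\pi_0,\pi_1,\ldots)$. If $\pi$ visits $D^+$, and $\pi_i$ is its last vertex there, then
\begin{align*}
M+C\ge U'\ge t+ai+G(\pi_i)-b\ge A(\pi_i)+G(\pi_i)+ai-a-2b\ge M+ai-a-2b.
\end{align*}
Hence $i\le C_0$ for a constant $C_0$. Whether or not $\pi$ visits $D^+$, its value therefore changes by at most $C$ when it is computed with $\tau$. This gives
\begin{align}\label{e.rough}
M\le A(v)+G(v)\le\alpha+G(v)\le U'+C\le M+2C.
\end{align}
In particular $|U'-M|\le C$ and $U''-U'\le C$ in all cases. Set $R:=C_0+5$.

\smallskip\textbf{Step 4: no loss away from the interface.}
We claim that $U''\le U'$ if every vertex of $D\cap B(v,R)$ has color $j$.

Suppose first that $\pi$ avoids $\psi(D)$. Then $v\notin D$, so $(v,\alpha,j)$ is still an entry at time $t+a$. The path $\pi$ has the same weights in the two problems, and the claim follows.

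Otherwise, the last vertex of $\pi$ in $\psi(D)$ is $u+j\be$, for some $u\in D\cap B(v,R-3)$ of color $j$. Starting from time $\alpha$, the path arrives there no earlier than $A(u)$. Indeed, either this vertex is $\pi_0$, so that $u=v$, or the arrival time is at least $t+a$. If $\pi$ ends there, then (i) gives $U''\le U'$. If not, its next vertex is $u'+j\be$ with $u'\notin D$. The edge between the two vertices has weight at least $\tau_{uu'}$, because either $u\in D_t$ and the weight has been reset to $b$, or $u$ is clean. Now use the entry $(u',A(u)+\tau_{uu'},j)$ at time $t+a$, followed by the rest of $\pi$, which avoids $\psi(D)$. This gives $U''\le U'$.

\smallskip\textbf{Step 5: summation.}
Suppose that $U''>U'$. By Step 4, some vertex of $D\cap B(v,R)$ has color $1-j$. The source of that color therefore reaches $v$ by time $t+a+bR$, and $t\le A(v)\le t+a+bR$. The source of color $j$ reaches $v$ by time $\alpha$, and $\alpha\le A(v)+C$ by \eqref{e.rough}. It follows that $|\Delta(v)-k|\le K$ and, by \eqref{e.rough} again, that $\delta(v)\le K$, for a constant $K$. If $v$ is not a source, it has a neighbor of color $j$, so both colors occur in $B(v,R)$. Thus $v\in\calN_k$, and
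\begin{align*}
V_{t+a}-V_t\le C\,\Ex\big[\#\{v\in\calN_k:t\le A(v)\le t+a+bR\}\big].
\end{align*}
The sum of the right side over $t\in a\Z$ is at most $C\,\Ex[\#\calN_k]$.

By \eqref{e.confine}, only finitely many $v$ satisfy $A(v)+G(v)\le M+2C$. So for all $t$ beyond a finite threshold determined by $\tau$, the minimum $U'$ is attained in (i). Every number in (i) is at least $\min\{G(\sx)-\theta\cdot\be,G(\so)+k\}$. Since $|U'-M|\le C$, letting $t\to\infty$ completes the proof.
\end{proof}

\subsection{Bounds on the interface}
The levels $k$ for which both colors occur near $v$ form an interval of length $\osc_v:=\max_{B(v,R)}\Delta-\min_{B(v,R)}\Delta\le4bR$. We will charge $\osc_v$ to the event that $\gamma_\sx$ and $\gamma_\so$ merge near $v$. To create this event, we lower weights along geodesics.

Let $\sigma$ be a self-avoiding path of $\ell$ edges, and let $r\in[0,\ell]$. To \textbf{lower $\sigma$ by $r$} means to replace $\tau_e$ by $a+e^{-r/\ell}(\tau_e-a)$ for each edge $e$ of $\sigma$. The weight of $\sigma$ then decreases by at most $br$. If $\sum_{e\in\sigma}(\tau_e-a)\ge\kappa\ell$, it decreases by at least $\kappa r/2$.

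\begin{lemma}\label{l.lower}
Fix a vertex $v$ and consider $\gamma_v$, or fix two vertices and consider the geodesic between them. Let $\sigma(\tau)$ be the block of $\ell$ consecutive edges of this path at a prescribed distance from its beginning or its end. Let $\Omega$ be the event that the path is unique and long enough, and let $\Psi_r\tau$ be obtained by lowering $\sigma(\tau)$ by $r$. Then $\Ex[g(\Psi_r\tau)\ind_\Omega]\le e^{Cr}\Ex g(\tau)$ for every measurable $g\ge0$.
\end{lemma}
\begin{proof}
No competing self-avoiding path gains more than the optimal one, so the latter remains the unique optimal path. Hence $\sigma(\Psi_r\tau)=\sigma(\tau)$, and the sets $\Omega\cap\{\sigma(\tau)=\sigma\}$ have disjoint images for distinct $\sigma$. On each of them, $\Psi_r$ is an affine map of $\ell$ coordinates with Jacobian $e^{-r}$. The logarithm of the density is Lipschitz, so the joint density changes by a factor of at most $e^{Cr}$. Change variables and sum over $\sigma$.
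\end{proof}

\begin{proposition}\label{p.sum}
Let $q\ge2+\log n$, and let $\varphi>0$ satisfy $\varphi(y+y')\le e^{|y'|}\varphi(y)$ for all $y,y'$. There is a random variable $\Lambda\ge1$ with $\norm{\Lambda}_{2q}\le Cq^{2d+2}$ and
\begin{align*}
\Ex\Big[\varphi(F_m)\sum_{v\in\calN}\osc_v\Big]\le\Ex[\varphi(F_m)\,\Lambda\,\Ov_x].
\end{align*}
\end{proposition}
\begin{proof}
Let $\ell:=\lceil C_1q^2\rceil$, with $C_1$ large. Call $v$ \emph{bad} if $B(v,2\ell)$ contains a self-avoiding path $\sigma$ of $\ell$ edges with $\sum_{e\in\sigma}(\tau_e-a)<\kappa\ell$, or a vertex $w\in\Pi_n$ with $\Xi(w)>\ell$. A given path has the first property with probability at most $(C\kappa)^\ell$. Fix $\kappa$ so small that, by a union bound and \eqref{e.Xi}, $\Pr[v\text{ is bad}]\le Ce^{-c\ell}$. Then fix constants $r_2$, $r_1$, and $i_0\in\Z_{>0}$, in this order, with
\begin{align}\label{e.const}
\tfrac12\kappa r_2>K_1:=K+2bR,\qquad\tfrac12\kappa r_1>K+br_2,\qquad ai_0>K_1+bR+br_2.
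\end{align}
We may assume that $\ell$ exceeds $r_1,r_2,i_0$, and $R$. Each modification below changes $F_m$ by at most $C$, and hence changes $\varphi(F_m)$ by a bounded factor. We divide $\calN$ into three classes.

\smallskip\textbf{Case 1: $v$ is bad, or lies within $2\ell$ of a source.}
Let $N$ be the number of such $v\in\calN$. By \eqref{e.defect}, they contribute at most $C\,\Ex[\varphi(F_m)N\Ov_x]$. By \eqref{e.Xi} and \eqref{e.confine}, $\Pr[v\in\calN]\le\min\{1,e^{Cn-c|v|}\}$. Hence, for $C_1$ large,
\begin{align*}
\norm{N}_{2q}\le C\ell^{d+1}+\sum_v\big(\Pr[v\in\calN]\,\Pr[v\text{ is bad}]\big)^{\frac1{4q}}\le C\ell^{d+1}+C(n+q)^{d+1}e^{-c\ell/q}\le C\ell^{d+1}.
\end{align*}

\smallskip\textbf{Case 2: not Case 1, and $\gamma_v$ has fewer than $2\ell$ edges.}
There is then a $w\in\Pi_n\cap B(v,2\ell)$. Lower by $r_2$ the last $\ell$ edges of the geodesic from $\sx$ to $v$. This gains more than $K$, so the new $\gamma_\sx$ contains a vertex $y$ of the lowered block. Let $w'$ be the endpoint of the new $\gamma_\sx$. In the original environment,
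\begin{align*}
T(y,w')-\theta\cdot w'\le T(y,w)-\theta\cdot w+br_2.
\end{align*}
Since $|y-w|\le3\ell$ and $\Xi(w)\le\ell$, this forces $|w'-v|\le C\ell$. By \eqref{e.defect}, the new overlap is at least $e^{-K-br_2}$. Lemma~\ref{l.lower} now bounds the contribution of $v$ by
\begin{align*}
C\,\Ex\big[\varphi(F_m)\Ov_x\ind\{\gamma_\sx\text{ ends in }B(v,C\ell)\}\big].
\end{align*}
The sum over $v$ is at most $C\ell^{d+1}\Ex[\varphi(F_m)\Ov_x]$.

\smallskip\textbf{Case 3: the remaining $v\in\calN$.}
Call the edges of $\gamma_v$ numbered $i_0+1,\ldots,i_0+\ell$ the \emph{trunk}. Lower the trunk by $r_1$, and mark quantities in the resulting environment $\tau^1$ by a superscript $1$. The number $G(v)$ decreases by the whole gain, and $G(\sx),G(\so)$ decrease by no more. Thus $\delta^1(v)\le K$, and $\delta^1(u)\le K_1$ for all $u\in B(v,R)$.

Fix $u\in B(v,R)$. Let $y$ lie on the $\tau^1$-geodesic from a source $s$ to $u$, and let $w$ be a vertex of the trunk. By \eqref{e.const},
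\begin{align}\label{e.order}
G^1(y)\ge G^1(s)-T^1(s,u)\ge G^1(u)-K_1>G^1(v)-ai_0+br_2\ge G^1(w)+br_2.
\end{align}
In particular, these geodesics avoid the trunk, and so $\Delta^1(u)=\Delta(u)$.

Suppose that $\Delta(u)\le\Delta^1_\infty$. In the opposite case, exchange the roles of the sources. Call the last $\ell$ edges of the geodesic from $\sx$ to $u$ the \emph{leg}. For $r\in[0,r_2]$, obtain $\tau^{2,r}$ from $\tau^1$ by lowering the leg by $r$. We claim that
\begin{align}\label{e.swing}
\Delta_\infty^{2,r_2}\le\Delta(u).
\end{align}
Consider $\gamma_\so$ in the environment $\tau^{2,r_2}$. If it avoids the leg, then $G^{2,r_2}(\so)=G^1(\so)$, whereas
\begin{align*}
G^{2,r_2}(\sx)\le T^1(\sx,u)+G^1(u)-K_1\le\Delta(u)+G^1(\so).
\end{align*}
Otherwise, let $y$ be its first vertex on the leg. A path from $\sx$ can join it at $y$, so $\Delta^{2,r_2}_\infty\le\Delta^1(y)$. Since $y$ lies on the geodesic from $\sx$ to $u$, the triangle inequality gives $\Delta^1(y)\le\Delta^1(u)$. This proves \eqref{e.swing}.

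Next we show that $\gamma_\sx$ and $\gamma_\so$ merge in $\tau^{2,r}$. A path from a source $s$ that avoids the trunk has value at least $G(s)-br_2$. On the other hand, $G^{2,r}(s)\le G(s)+K-\frac12\kappa r_1<G(s)-br_2$. So both optimal paths visit the trunk. We have $G^1-br_2\le G^{2,r}\le G^1$, and $G^{2,r}$ decreases along optimal paths. By \eqref{e.order}, neither path visits the leg after the trunk. Both therefore follow $\gamma_v$ through the last vertex of the trunk.

Let $\mathfrak m$ denote the vertex at which the common final segment of $\gamma_\sx$ and $\gamma_\so$ begins, whenever there is one. The function $r\mapsto\Delta^{2,r}_\infty$ is Lipschitz with constant $2b$. Its derivative, where it exists, vanishes unless some edge of the leg belongs to exactly one of the two paths. Along that path, $\mathfrak m$ then lies between this edge and the end of the trunk. Both of these are in $B(v,2\ell)$, so $\mathfrak m\in B(v,C\ell)$. By \eqref{e.swing},
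\begin{align*}
|\Delta(u)-\Delta^1_\infty|\le2b\int_0^{r_2}\ind\{\mathfrak m(\tau^{2,r})\in B(v,C\ell)\}\,\d r.
\end{align*}
The uniqueness of optimal paths used here holds almost surely for almost every $r$, by Lemma~\ref{l.lower}.

Now use $\osc_v\le2\sum_{u\in B(v,R)}|\Delta(u)-\Delta^1_\infty|$. For each $u$, each source, and each $r$, apply Lemma~\ref{l.lower} to the trunk and then to the leg. The contribution of $v$ is at most
\begin{align*}
C\,\Ex\big[\varphi(F_m)\ind\{\mathfrak m\text{ exists and lies in }B(v,C\ell)\}\big].
\end{align*}
When $\mathfrak m$ exists we have $\Ov_x=1$. So the sum over $v$ is again at most $C\ell^{d+1}\Ex[\varphi(F_m)\Ov_x]$. The proposition follows with $\Lambda:=C(\ell^{d+1}+N)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key} for FPP]
Put $k':=-k-\theta\cdot(x+\be)$. By \eqref{e.Hfpp}, Proposition~\ref{p.interp} reads
\begin{align*}
\Ex(F_{m+1}-k')_+-\Ex(F_m-k')_+\le C\,\Ex[\#\calN_k].
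\end{align*}
If $\calN_k\ne\emptyset$, then $|F_m-k'|\le C$ by \eqref{e.defect}. Apply \eqref{e.hinge} to $g(y):=\Ex f(y+\zeta)$. The logarithm of the logistic density is $1$-Lipschitz, so $\varphi:=g''$ satisfies the hypothesis of Proposition~\ref{p.sum}. The left side of \eqref{e.key} is thus at most
\begin{align*}
C\,\Ex\Big[\varphi(F_m)\int_\R\#\calN_k\,\d k\Big]\le C\,\Ex\Big[\varphi(F_m)\Big(4K\ind\{\calN\ne\emptyset\}+\sum_{v\in\calN}\osc_v\Big)\Big].
\end{align*}
We have $\ind\{\calN\ne\emptyset\}\le e^K\Ov_x$ and $\varphi(y)=\Ex f''(y+\zeta)$. Proposition~\ref{p.sum} now gives \eqref{e.key}.
\end{proof}

\section{Proofs of Theorems~\ref{t.she}, \ref{t.fpp}, and \ref{t.refined}}\label{s.proof}
We begin by turning Proposition~\ref{p.key} into a recursion for $s_m:=\norm{F_m+\zeta}_q$. H\"older's inequality gives $s_{m+1}^q\le s_m^q+q^2s_m^{q-2}\norm{\Lambda\Ov_{m\be}}_{q/2}$. Since $(1+y)^{2/q}\le1+2y/q$, we obtain
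\begin{align}\label{e.rec}
s_{m+1}^2\le s_m^2+CQ\,\norm{\Ov_{m\be}}_{2q/3},\qquad s_1\le Cq.
\end{align}
Use $\Ov\le1$, with $q=2$ for the SHE and $q=2+\log n$ for FPP, and change one coordinate of $x$ at a time. This proves Theorems~\ref{t.she}(a) and \ref{t.fpp}(a).

\begin{proof}[Proof of Theorem~\ref{t.refined}]
Set $S(\eta,n,q):=\sup_{|\theta-\theta_0|\le\eta}\norm{\calH_\theta(n,0)-n\lambda(\theta)}_q$, and fix a small $\eta_1\in(0,1]$. We show by induction over $\eta\in\{\eta_1,\eta_1/2,\ldots\}$ that, for a large constant $M$,
\begin{align}\label{e.ind}
S(\eta,n,q)\le M(n\eta^2+Q/\eta)\qquad\text{for all }n\ge1\text{ and }q\ge2+\log n.
\end{align}
For $\eta=\eta_1$ this follows from \eqref{e.apriori}, which gives $S\le C(n+q)$. Assume \eqref{e.ind} for $2\eta$, and let $|\theta-\theta_0|\le\eta$. The constants below do not depend on $M$.

Take $u=\eta\be$ in \eqref{e.ov}. Convexity and \eqref{e.reg} give $0\le\lambda(\theta+u)+\lambda(\theta-u)-2\lambda(\theta)\le C\eta^2$. Hence, uniformly in $x$,
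\begin{align*}
\norm{W}_q\le Cn\eta^2+4S(2\eta,n,q)\le CM(n\eta^2+Q/\eta)=:\omega.
\end{align*}
Since $\Ov_{m\be}\le\ind\{W\ge\eta m/2\}+e^{-\eta m/4}$, Markov's inequality yields
\begin{align*}
\sum_{m\ge1}\norm{\Ov_{m\be}}_{2q/3}\le\sum_{m\ge1}\Big(\min\Big\{1,\frac{2\omega}{\eta m}\Big\}^{3/2}+e^{-\eta m/4}\Big)\le\frac{C\omega}\eta.
\end{align*}
By \eqref{e.rec}, $\sup_ms_m^2\le CQ\omega/\eta$. Translations of an i.i.d.\ field are mixing. So as $m\to\infty$, the variable $F_m$ converges in law to the difference of two independent copies of $X_\theta(n)$. Jensen's inequality and Fatou's lemma give
\begin{align}\label{e.X}
\norm{X_\theta(n)}_q\le\liminf_{m\to\infty}s_m\le C\sqrt M\big(\sqrt{Qn\eta}+Q/\eta\big).
\end{align}

It remains to bound the nonrandom part. Replacing $(n,q)$ by $(2^jn,q+j)$ multiplies the right side of \eqref{e.X} by at most $2^{j/2}(1+j)^{2d+3}$. Lemma~\ref{l.double} therefore gives
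\begin{align*}
|\Ex\calH_\theta(n,0)-n\lambda(\theta)|\le C\sum_{j\ge0}2^{-j}\big(1+\norm{X_\theta(2^jn)}_{q+j}\big)\le C\sqrt M\big(\sqrt{Qn\eta}+Q/\eta\big).
\end{align*}
Thus $S(\eta,n,q)\le C\sqrt M(\sqrt{Qn\eta}+Q/\eta)$. Since $\sqrt{Qn\eta}\le n\eta^2+Q/\eta$, this closes the induction when $M$ is large. It also proves the theorem for dyadic $\eta\le\eta_0:=\eta_1/2$. The general case follows because $S$ is monotone in $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.she}(b) and (c)]
Write $Y:=\calH_\theta(n,0)-n\lambda(\theta)$. Theorem~\ref{t.refined} gives $\norm{Y}_q\le C(n^{1/3}q^{2/3}+q)$ for $q\ge2+\log n$. The smallest such $q$ gives the bound on the second moment. Markov's inequality and an optimization over $q$ give
\begin{align*}
\Pr[|Y|\ge y]\le e^2n\exp\big(-c\min\{y^{3/2}n^{-1/2},y\}\big),\qquad y>0.
\end{align*}
Integrating this bound, we get $\Ex e^{|pY|}\le Cn^2e^{Cn|p|^3}$ for $|p|\le c/2$. These two estimates prove (c).

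For the endpoint, let $\eta:=(n^{-1}\log n)^{1/3}$ and $\bv:=\nabla\lambda(\theta)$. By \eqref{e.tilt}, \eqref{e.reg}, and Theorem~\ref{t.refined}, with probability tending to one we have $\sum_z\rho_0(z)e^{\pm\eta(z_i-n\bv_i)}\le e^{Cn\eta^2}$ for every $i$. On this event, $\rho_0$ gives mass at most $2de^{-n\eta^2}$ to the set $\{|z-n\bv|_\infty\ge(C+1)n\eta\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.fpp}(b)]
Let $\nu:=\nabla\mu^*(\phi)$, so that $\mu(\nu)=\phi\cdot\nu=1$. By lattice symmetry we may assume that $\nu$ is a positive multiple of $(1,\bv)$, with $\bv\in\R^d$. Write $\phi=(\phi_0,\theta_0)$. If $\mu(z)=1$, regularity gives $1-\phi\cdot z\ge u\cdot(z-\nu)-K|u|^2$ for small $u$. Take $u$ to be a small multiple of $z-\nu$. By homogeneity,
\begin{align}\label{e.curv}
\mu(z)-\phi\cdot z\ge c\,\mu(z)\,|z/\mu(z)-\nu|^2\qquad\text{for all }z\neq0.
\end{align}
The right side is at least $c|z|$ when the first coordinate of $z$ is nonpositive. In particular $\theta_0\in\Theta$. For $z=(1,y)$, it is at least $c\min\{|y-\bv|^2,|y-\bv|\}$. By \eqref{e.lambda}, $\lambda(\theta_0)=-\phi_0$, and $\lambda$ is regular at $\theta_0$ with gradient $\bv$.

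Let $r$ be large. Set $q:=C_2\log r$, $\eta:=(Q/r)^{1/3}$, $S:=r\eta^2$, and $B:=B(0,C_2r)$, with $C_2$ large. Apply Theorem~\ref{t.refined}, Markov's inequality, and a union bound. With probability at least $1-Cr^{-10}$, we have $|\calH_\theta(n,0)-n\lambda(\theta)|\le CS$ for all $n\le2C_2r$, for $\theta\in\{\theta_0,\theta_0\pm\eta\be_i\}$, and for all translates of the environment by points of $B$. Consequently, for $y,z\in B$ with $z-y=(n,\xi)$ and $n\ge1$,
\begin{align}\label{e.lower}
T(y,z)\ge\phi\cdot(z-y)+\eta|\xi-n\bv|_\infty-CS.
\end{align}
By \eqref{e.curv} and \eqref{e.tal}, the same holds for $n\le0$, outside another event of probability $Cr^{-10}$. Since $T_\phi(r)\le Cr$, the optimal path lies in $B$, and so $T_\phi(r)\ge r-CS$.

For the upper bound, let $n:=\lceil2r/a\rceil$, and let $z^*$ be the endpoint of the path that attains $\calH_{\theta_0}(n,0)$. By \eqref{e.confine}, this path lies in $B$, except with probability $Ce^{-cr}$. We have $2r\le T(0,z^*)\le\phi\cdot z^*+CS$. So the path has a first vertex $z$ with $\phi\cdot z\ge r$, and by \eqref{e.lower},
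\begin{align*}
T_\phi(r)\le T(0,z^*)-T(z,z^*)\le\phi\cdot z+CS\le r+CS.
\end{align*}
The same subtraction shows that every vertex $y=(n',\xi)$ on the path attaining $T_\phi(r)$ has $T(0,y)\le\phi\cdot y+CS$. By \eqref{e.lower}, $|\xi-n'\bv|_\infty\le CS/\eta$. The theorem follows, since $S=r^{1/3}Q^{2/3}$, $S/\eta=r^{2/3}Q^{1/3}$, and $Q\le C(\log r)^{2d+3}$.
\end{proof}

We close with the point-to-point problem. Its hypothesis, unlike those above, is not known to hold anywhere. In FPP it holds in any direction near which the limit shape is $C^2$ and positively curved.

\begin{proposition}\label{p.p2p}
In either model, suppose that $\lambda(\theta_0+u)=\lambda(\theta_0)+\bv\cdot u+\frac12u\cdot\Sigma u+o(|u|^2)$, with $\Sigma$ positive definite. Then, for $n\geq2$, with probability at least $1-Cn^{-10}$,
\begin{align*}
\big|\calL(0,0;n,\lfloor n\bv\rfloor)-n(\lambda(\theta_0)-\theta_0\cdot\bv)\big|\le Cn^{1/3}(\log n)^{2d+2}.
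\end{align*}
\end{proposition}
\begin{proof}
Set $\bar\calL(s,x;t,z):=\calL(s,x;t,z)+\theta_0\cdot(z-x)-(t-s)\lambda(\theta_0)$. The upper bound follows from Theorem~\ref{t.refined}, since $\bar\calL(0,0;n,z)\le\calH_{\theta_0}(n,0)-n\lambda(\theta_0)$. For the lower bound, we steer the path by tilting.

Let $q:=C_2\log n$ with $C_2$ large, and let $M$ be a large constant. For $M^2Q\le m\le n$, set $\eta_m:=(MQ/m)^{1/3}\le M^{-1/3}$. For tilts within $C\eta_m$ of $\theta_0$, the bound of Theorem~\ref{t.refined} at time $m$ is $CM^{-1/2}m\eta_m^2$. Also, $\calH_\theta(m,0)$ exceeds the largest term in its defining $\bigoplus$ by at most $C\log n$, except with probability $Ce^{-n}$, as in \eqref{e.far}. We work on the event that these bounds hold for the polynomially many tilts, times, and starting points used below.

Take a starting point $(s,x)$ and a $y\in\Z^d$ with $|y|\le2m\eta_m$. Put $u:=\Sigma^{-1}y/m$, and let $z$ maximize $\calL(s,x;s+m,z)+(\theta_0+u)\cdot z$. Compare with the tilts $\theta_0+u\pm\e\eta_m\be_i$, and use the expansion of $\lambda$. This gives
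\begin{align*}
|z-x-m\bv-y|\le C(\e+o(1)/\e)\,m\eta_m,\qquad\bar\calL(s,x;s+m,z)\ge-Cm\eta_m^2,
\end{align*}
where $o(1)\to0$ as $M\to\infty$. Choose $\e$ and then $M$ so that the first bound is at most $\frac14m\eta_m$.

Start at $(0,0)$. From the current point $(s,x)$, take such a step with $m=\lfloor(n-s)/2\rfloor$ and $y=\lfloor s\bv\rfloor-x$. The quantity $m\eta_m$ is proportional to $m^{2/3}$, and $m$ roughly halves at each step, so the condition $|y|\le2m\eta_m$ persists. Stop when $m<M^2Q$. The remaining time and the remaining distance to $\lfloor n\bv\rfloor$ are then at most $CQ$, and a single path finishes at a cost of at most $CQ$. For the SHE, this last bound follows from \eqref{e.ass}, Markov's inequality, and a union bound. By \eqref{e.comp}, the total loss is at most $CQ+C\sum m\eta_m^2\le C(Q+n^{1/3}Q^{2/3})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ale} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).
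\bibitem{AZ} K.~S. Alexander and N.~Zygouras. Subgaussian concentration and rates of convergence in directed polymers. \emph{Electron. J. Probab.} 18 (2013).
\bibitem{ACQ} G.~Amir, I.~Corwin, and J.~Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem{ADH} A.~Auffinger, M.~Damron, and J.~Hanson. \emph{50 Years of First-Passage Percolation}. Amer. Math. Soc., 2017.
\bibitem{BCS} M.~Bal\'azs, E.~Cator, and T.~Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11 (2006).
\bibitem{BR} M.~Bena\"im and R.~Rossignol. Exponential concentration for first passage percolation through modified Poincar\'e inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44 (2008).
\bibitem{BKS} I.~Benjamini, G.~Kalai, and O.~Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31 (2003).
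\bibitem{BK} J.~van den Berg and H.~Kesten. Inequalities for the time constant in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{Cha} S.~Chatterjee. The universal relation between scaling exponents in first-passage percolation. \emph{Ann. of Math.} 177 (2013).
\bibitem{DHS} M.~Damron, J.~Hanson, and P.~Sosoe. Sublinear variance in first-passage percolation for general distributions. \emph{Probab. Theory Related Fields} 163 (2015).
\bibitem{DT} S.~Das and L.-C. Tsai. Fractional moments of the stochastic heat equation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57 (2021). arXiv:1910.09271.
\bibitem{DEP} B.~Dembin, D.~Elboim, and R.~Peled. Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation. \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{EJS} E.~Emrah, C.~Janjigian, and T.~Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. Preprint, 2020.
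\bibitem{GRSY} N.~Georgiou, F.~Rassoul-Agha, T.~Sepp\"al\"ainen, and A.~Yilmaz. Ratios of partition functions for the log-gamma polymer. \emph{Ann. Probab.} 43 (2015).
\bibitem{GQ} Y.~Gu and J.~Quastel. Integration by parts and invariant measure for KPZ. Preprint, 2024.
\bibitem{HP} O.~H\"aggstr\"om and R.~Pemantle. First passage percolation and a model for competing spatial growth. \emph{J. Appl. Probab.} 35 (1998).
\bibitem{HH} D.~A. Huse and C.~L. Henley. Pinning and roughening of domain walls in Ising systems due to random impurities. \emph{Phys. Rev. Lett.} 54 (1985).
\bibitem{Joh} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000).
\bibitem{Kar} M.~Kardar. Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities. \emph{Nuclear Phys. B} 290 (1987).
\bibitem{KPZ} M.~Kardar, G.~Parisi, and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56 (1986).
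\bibitem{Kes} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{LNS} B.~Landon, C.~Noack, and P.~Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. \emph{Ann. Probab.} 51 (2023). arXiv:2011.12812.
\bibitem{NP} C.~M. Newman and M.~S.~T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).
\bibitem{Sep} T.~Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. \emph{Ann. Probab.} 40 (2012).
\bibitem{Tal} M.~Talagrand. A new look at independence. \emph{Ann. Probab.} 24 (1996).
\end{thebibliography}
\end{document}
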